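\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cL}{\mathcal L}
\newcommand{\R}{\mathbb R}
\newcommand{\sub}{\mathrm{sub}}

\begin{document}

\title{The spectral function of a first order system\\ with variable multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study an elliptic self-adjoint first order system on a closed manifold, with no assumption on the multiplicities of the eigenvalues of its principal symbol. We give a formula for the second asymptotic coefficient of the spectral function. We prove that the counting function has two-term asymptotics if the periodic \emph{unbroken} trajectories fill a set of measure zero. These are the trajectories which follow one branch of the eigenvalues to infinite order at every point, crossings included. For a real-analytic principal symbol this condition is necessary and sufficient for two-term asymptotics to hold for all choices of lower order terms. Finally, we characterise the massless Dirac operator in odd dimensions, up to local gauge transformations, by two numbers determined by the eigenvalues.
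\end{abstract}

\tableofcontents

\section{Main results}
\label{main}

Chervova, Downes and Vassiliev \cite{CDV} obtained two-term spectral asymptotics for first order systems whose principal symbol has simple eigenvalues. Our aim is to remove this assumption and to put nothing in its place. There are two difficulties, cf.~\cite[Section 10]{AFV}.
\begin{itemize}
\item The formula of \cite{CDV} for the second coefficient contains derivatives of eigenvectors, and these need not exist where eigenvalues cross.
\item In the presence of crossings there is, in general, no Hamiltonian flow. The sufficient conditions known to us either ask that most trajectories avoid the crossings, or take into account trajectories which jump from one eigenvalue to another. Section~\ref{review} gives the references.
\end{itemize}

Let $M$ be a closed connected manifold of dimension $n\ge2$, and let $A$ be a symmetric classical first order pseudodifferential operator acting on $m$-columns of half-densities. Its principal symbol $A_1$ and subprincipal symbol $A_\sub$ are Hermitian matrix-functions on $T'M:=T^*M\setminus\{\xi=0\}$. We assume that $\det A_1\ne0$ and, to exclude a trivial case, that $A_1$ has a positive eigenvalue.

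Let $\lambda_k$ and $v_k$ be the eigenvalues and orthonormal eigenfunctions of $A$. The objects of study are the \emph{spectral function} and the \emph{counting function},
\[
e(\lambda,x,x):=\sum_{0<\lambda_k<\lambda}\|v_k(x)\|^2,
\qquad
N(\lambda):=\int_Me(\lambda,x,x)\,dx .
\]
As in \cite{CDV}, we write
\[
\{P,R\}:=P_{x^\alpha}R_{\xi_\alpha}-P_{\xi_\alpha}R_{x^\alpha},
\qquad
\{P,Q,R\}:=P_{x^\alpha}QR_{\xi_\alpha}-P_{\xi_\alpha}QR_{x^\alpha}.
\]

\

\textbf{Result 1: the second coefficient.}
At each point of $T'M$ choose an orthonormal basis of eigenvectors $v^{(j)}$ of $A_1$, with eigenvalues $h^{(j)}$, and put $P^{(j)}:=v^{(j)}[v^{(j)}]^*$. The choice need not be continuous. Let $G(u):=u^{1-n}/(n-1)$ for $u>0$ and $G(u):=0$ for $u<0$, and let $G[\cdot,\cdot,\cdot]$ be the second divided difference of $G$. Define
\begin{equation}
\label{a}
a(x):=(2\pi)^{-n}\sum_j\ \int_{0<h^{(j)}(x,\xi)<1}d\xi ,
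\end{equation}
\begin{multline}
\label{b}
b(x):=(2\pi)^{-n}\int_{|\xi|=1}\Bigl(\sum_jG'(h^{(j)})\tr(P^{(j)}A_\sub)\\
+\frac i2\sum_{j,l}G[h^{(j)},h^{(j)},h^{(l)}]\tr\bigl(P^{(j)}\{A_1,P^{(l)},A_1\}\bigr)\Bigr)dS_\xi ,
\end{multline}
where $dS_\xi$ is the Euclidean surface element in local coordinates, and put $a:=\int_Ma(x)\,dx$, $b:=\int_Mb(x)\,dx$. Only $A_1$ is differentiated in (\ref{b}). There are no small denominators, because
\[
G[u,u,v]=\frac1{n-1}\sum_{p=1}^{n-1}p\,u^{-p-1}v^{p-n}\qquad\text{for }u,v>0 .
\]

\begin{theorem}
\label{T1}
Let $\rho$ be a Schwartz function whose Fourier transform has sufficiently small support and equals $1$ near zero. Then, uniformly in $x$, as $\lambda\to+\infty$,
\[
\int e(\lambda-\mu,x,x)\rho(\mu)\,d\mu=a(x)\lambda^n+b(x)\lambda^{n-1}+
\begin{cases}O(\lambda^{n-2}),&n\ge3,\\ O(\ln\lambda),&n=2.\end{cases}
\]
\end{theorem}

\textbf{Result 2: two-term asymptotics.}
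The energy surface is the compact set
\[
\Sigma:=\{z\in T'M:\ \det(A_1(z)-I)=0\}.
\]
A subset of $\Sigma$ is \emph{null} if its radial projection to the cosphere bundle $S^*M$ has measure zero. A smooth function is \emph{flat} at a point if its Taylor series there is zero. We write $H_h:=(h_\xi,-h_x)$.

\begin{definition}
A point $z\in\Sigma$ is \emph{split} if near $z$ there are smooth real functions $h^1,\ldots,h^l$ and smooth, nonzero, mutually orthogonal projections $P^1,\ldots,P^l$ such that $h^a(z)=1$, each $(A_1-h^a)P^a$ is flat at $z$, and $\sum_aP^a(z)$ is the orthogonal projection onto $\ker(A_1(z)-I)$. The $h^a$ are called \emph{branches} at $z$. The point is \emph{regular} if one can take $l=1$.
\end{definition}

The Taylor series of the branches are the formal power series roots of the characteristic polynomial of $A_1$ with constant term $1$. Hence they do not depend on any choices.

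\begin{definition}
A $C^1$ curve $\gamma(t)=(x(t),\xi(t))$ in $\Sigma$ is an \emph{unbroken trajectory} if for every $t_0$ the point $\gamma(t_0)$ is split and has a branch $h$ with
\begin{equation}
\label{unbroken}
\dot\gamma(t)=H_h(\gamma(t))+O(|t-t_0|^\infty).
\end{equation}
It is a \emph{loop} starting at $\gamma(0)$ if $x(T)=x(0)$ for some $T>0$. The \emph{nonperiodicity condition} is that the points lying on periodic unbroken trajectories form a null set.
\end{definition}

The following is our main theorem.

\begin{theorem}
\label{T2}
{\rm(i)} Under the nonperiodicity condition,
\begin{equation}
\label{twoterm}
N(\lambda)=a\lambda^n+b\lambda^{n-1}+o(\lambda^{n-1}),\qquad\lambda\to+\infty .
\end{equation}
{\rm(ii)} If the starting points of unbroken loops form a null set, then
\[
\lambda^{1-n}\bigl(e(\lambda,x,x)-a(x)\lambda^n\bigr)\to b(x)\quad\text{in }L^p(M)\text{ for every }p<\infty .
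\]
\end{theorem}

In the analytic category the hypothesis of (i) cannot be weakened.

\begin{theorem}
\label{T3}
Let $M$ and $A_1$ be real-analytic. Then {\rm(\ref{twoterm})} holds for every symmetric operator with principal symbol $A_1$ if and only if the nonperiodicity condition holds.
\end{theorem}

Some comments on these statements are in order.
\begin{itemize}
\item For simple eigenvalues, unbroken trajectories are the usual Hamiltonian trajectories and (\ref{b}) is the formula of \cite{CDV}, see Remark~\ref{simple}. So Theorem~\ref{T2}(i) contains their theorem on the counting function.
\item In Theorem~\ref{T2} the symbol is only $C^\infty$. It need not be smoothly diagonalisable, the crossings may be of infinite order, and the set where multiplicities change may have positive measure.
\item In Example~\ref{zoll} almost every point of $\Sigma$ lies on a periodic broken trajectory, and yet Theorem~\ref{T2}(i) applies.
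\item We do not prove that nonperiodicity is necessary for non-analytic symbols. Nor do we prove convergence in (ii) at a prescribed point $x$.
\end{itemize}

\textbf{Result 3: the massless Dirac operator.}
Suppose now that $n\ge3$ is odd, $m=2^{(n-1)/2}$, the operator $A$ is differential, and $A_1=\sigma^\alpha\xi_\alpha$ satisfies $A_1^2=g^{\alpha\beta}\xi_\alpha\xi_\beta I$ for a Riemannian metric $g$. For $n=3$ this is the class in \cite[Theorem 1.1]{CDV}. The massless Dirac operator is $W:=-i\sigma^\alpha\nabla_\alpha$, transferred to half-densities. Here $\nabla$ is the unitary connection compatible with the $\sigma^\alpha$ whose connection matrix is trace-free. Write
\[
\sum_ke^{-t\lambda_k^2}\sim(4\pi t)^{-n/2}\bigl(\alpha_0(A)+\alpha_1(A)t+\alpha_2(A)t^2+\ldots\bigr),\qquad t\to0^+ .
\]
The numbers $\alpha_j(W)$ depend on the metric only.

\begin{theorem}
\label{T4}
We have $\alpha_1(A)\ge\alpha_1(W)$, with equality if and only if $A=W+\sigma^\alpha\omega_\alpha$ for a real $1$-form $\omega$. In that case $\alpha_2(A)-\alpha_2(W)=\frac m3\|d\omega\|_{L^2}^2$. Thus $A$ is locally of the form $e^{i\theta}We^{-i\theta}$, with $\theta$ real, if and only if $\alpha_1(A)=\alpha_1(W)$ and $\alpha_2(A)=\alpha_2(W)$. If $H^1(M;\R)=0$, then $\theta$ can be chosen globally.
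\end{theorem}

The characterisation in \cite{CDV} uses two pointwise conditions, one of them on the subprincipal symbol. Here both are replaced by numbers computed from the eigenvalues. The factor $e^{i\theta}$ is unavoidable, since it does not change the spectral function.

\section{The propagator for small times}
\label{short}

Put $\hbar:=1/\lambda$. We fix auxiliary Riemannian metrics on $M$ and $T'M$, with distances denoted by $d$, such that the projection to $M$ does not increase distances. The first metric also identifies densities with functions. We write $\Tr$ for the operator trace and $\|\cdot\|_2$, $\langle\cdot,\cdot\rangle$ for the Hilbert--Schmidt norm and inner product.

Let $\Op$ be a semiclassical quantisation on half-densities, glued from Weyl quantisations in charts \cite{DS,Zw}. For symbols supported in a fixed compact subset of $T'M$,
\begin{gather*}
\Op(q)\Op(q')=\Op\bigl(qq'+\tfrac{i\hbar}2\{q,q'\}\bigr)+O(\hbar^2),\\
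\|\Op(q)\|\le C\sup|q|+O(\hbar^{1/2}).
\end{gather*}
In such products $\hbar A$ acts with symbol $A_1+\hbar A_\sub+O(\hbar^2)$. Each remainder is controlled by a fixed $C^N$ norm of the symbols.

The Liouville measure $\cL$ on $\Sigma$ is defined by
\[
\int f\,d\cL:=(2\pi)^{-n}\int_M\int_{|\xi|=1}\sum_{h^{(j)}>0}f\bigl(x,\xi/h^{(j)}\bigr)\,(h^{(j)})^{-n}\,dS_\xi\,dx .
\]
Its sets of measure zero are the null sets, and its projection to $S^*M$ has bounded density.

We say that $\psi$ has \emph{frequencies in} an open set $J$ if $\psi(\mu)=\int e^{-i\tau\mu}\hat\psi(\tau)\,d\tau$ with $\hat\psi\in C_0^\infty(J)$. The next theorem holds for all multiplicities. It is due to Ivrii \cite{Iv98}; see Corollary 2.1.3, Proposition 2.1.5 and Remark 2.1.7 in \cite{Iv16}.

\begin{theorem}
\label{ivrii}
There are constants $T_0,C_0>0$ and densities $c_0,c_1$ with the following properties. Let $\psi$ have frequencies in $(-\sigma,\sigma)$, $\sigma\le T_0$, and let $\lambda\to+\infty$.

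{\rm(i)} Uniformly in $x$,
\begin{multline*}
\sum_k\psi(\lambda-\lambda_k)\|v_k(x)\|^2\\
=\int\psi(\mu)\bigl(c_0(x)(\lambda-\mu)^{n-1}+c_1(x)(\lambda-\mu)^{n-2}\bigr)d\mu+O(\lambda^{n-3}).
\end{multline*}

{\rm(ii)} For scalar $f\in C_0^\infty(T'M)$,
\[
\Tr\bigl(\Op(f)\psi(A-\lambda)\bigr)=\lambda^{n-1}\int\psi\,d\mu\int f\,d\cL+O(\lambda^{n-2}).
\]

{\rm(iii)} The kernel of $\psi(A-\lambda)$ is microlocally $O(\hbar^\infty)$ outside the compact set $\{(z,w)\in\Sigma\times\Sigma:\ d(z,w)\le C_0\sigma\}$.
\end{theorem}

Here $z=(x,\xi)$, $w=(y,\eta)$, and for kernels we make the usual change of sign of $\eta$. We note two consequences. First, (i) applied to $\pm A$ with $\psi\ge0$ gives
\begin{equation}
\label{window}
\sum_{|\lambda_k-\mu|\le1}\|v_k(x)\|^2\le C(1+|\mu|)^{n-1},\qquad\mu\in\R .
\end{equation}
Secondly, by the uniform boundedness principle, the remainder in (ii) is at most $C\lambda^{n-2}\|f\|_{C^N}$ for some $N$, when $\psi$ is fixed and $f$ is supported in a fixed compact set.

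\section{Mollified spectral asymptotics}

In this section we prove Theorem~\ref{T1}. It suffices to show that $c_0=na(x)$ and $c_1=(n-1)b(x)$. The theorem then follows by integrating Theorem~\ref{ivrii}(i) in $\lambda$ with $\psi=\rho$, because by (\ref{window}) the nonpositive eigenvalues contribute $O(\lambda^{-\infty})$ to that sum.

Take $\varphi\in C_0^\infty(0,+\infty)$. All moments of $\rho$ of positive order vanish, so Theorem~\ref{ivrii}(i) gives
\begin{equation}
\label{weak}
\sum_k\varphi(\hbar\lambda_k)\|v_k(x)\|^2=\hbar^{-n}\int\varphi(\mu)\bigl(c_0\mu^{n-1}+\hbar c_1\mu^{n-2}\bigr)d\mu+O(\hbar^{2-n}).
\end{equation}
We compute the same quantity by functional calculus \cite[Chapter 8]{DS}. Put $R:=(\zeta-A_1)^{-1}$. By the product rule, the parametrix of $\zeta-\hbar A$ has Weyl symbol
\[
R+\hbar R\bigl(A_\sub+\tfrac i2\{A_1,R,A_1\}\bigr)R+O(\hbar^2).
\]
Substitute $R=\sum_jP^{(j)}/(\zeta-h^{(j)})$ and apply the Helffer--Sj\"ostrand formula. The trace of the Weyl symbol of $\varphi(\hbar A)$ is then, modulo $O(\hbar^2)$,
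\begin{multline*}
\sum_j\varphi(h^{(j)})+\hbar\sum_j\varphi'(h^{(j)})\tr(P^{(j)}A_\sub)\\
+\frac{i\hbar}2\sum_{j,l}\varphi[h^{(j)},h^{(j)},h^{(l)}]\tr\bigl(P^{(j)}\{A_1,P^{(l)},A_1\}\bigr).
\end{multline*}
The left-hand side of (\ref{weak}) is $(2\pi\hbar)^{-n}$ times the integral of this expression in $\xi$. The first sum gives $c_0=na(x)$. For the other two, use polar coordinates and put
\[
F(u):=\int_0^\infty\varphi(su)s^{n-2}ds=(n-1)G(u)\int\varphi(\mu)\mu^{n-2}d\mu .
\]
The two traces are homogeneous in $\xi$ of degrees $0$ and $1$, so the radial integrals are
\[
\int_0^\infty\varphi'(su)s^{n-1}ds=F'(u),\qquad\int_0^\infty\varphi[su,su,sv]s^nds=F[u,u,v].
\]
Hence $c_1=(n-1)b(x)$.~$\square$

\begin{remark}
\label{simple}
{\rm Suppose the eigenvalues are simple, and put $\kappa_{jl}:=\{[v^{(j)}]^*,P^{(l)},v^{(j)}\}$. Then $\kappa_{jl}=-\kappa_{lj}$ and $\tr(P^{(j)}\{A_1,P^{(l)},A_1\})=(h^{(j)}-h^{(l)})^2\kappa_{jl}$. Since $(u-v)^2G[u,u,v]=(u-v)G'(u)-G(u)+G(v)$, the integrand in (\ref{b}) is the sum, over positive eigenvalues $h$ with eigenvectors $v$, of
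\[
-h^{-n}\Bigl(v^*A_\sub v-\frac i2\{v^*,A_1-h,v\}+\frac i{n-1}h\{v^*,v\}\Bigr).
\]
This is the formula of \cite{CDV}, written as a surface integral.}
\end{remark}

\section{Structure of the crossings}

We use the following elementary fact. The zeros of a smooth function at which it is not flat lie in countably many smooth hypersurfaces. Indeed, at such a zero some derivative vanishes and has nonzero gradient.

We restrict $A_1$ to the unit cosphere bundle $S^*M$, of dimension $2n-1$. Eigenvalues and projections defined there are extended by homogeneity of degrees $1$ and $0$.

\begin{lemma}
\label{strata}
The non-regular points of $\Sigma$ project into the union of a set $\mathcal N$ of $(2n-2)$-dimensional Hausdorff measure zero and countably many compact sets $Z\subset S^*M$ of the following kind. There are coordinates $(p,s)\in\R^{2n-2}\times\R$ in which $Z\subset\{s=0\}$, and near $Z$
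\begin{equation}
\label{normal}
A_1=\sum_ah^aP^a+E,\qquad h^a-h^b=s^{k_{ab}}u_{ab}\quad(a\ne b).
\end{equation}
Here all functions are smooth, the $P^a$ are nonzero mutually orthogonal projections with sum $I$, the $k_{ab}$ are nonnegative integers, $u_{ab}\ne0$ on $Z$, and $E$ is flat at every point of $Z$.

In particular, almost every point of $\Sigma$ is regular.
\end{lemma}

\emph{Proof\ }
Each group of consecutive eigenvalues of $A_1$ has a smooth spectral projection $P$ and a smooth mean value $h$ on the open cone where it is separated from the other eigenvalues. A non-regular point is a non-flat zero of one of the finitely many functions $(A_1-h)P$. So the non-regular points project into countably many hypersurfaces.

It remains to show that, for any smooth Hermitian matrix-function $B$ in place of $A_1$, almost all of $\{s=0\}$ is covered by countably many compact sets near which (\ref{normal}) holds. We use induction on the size of $B$, size one being trivial. Subtracting a scalar, we may assume $\tr B=0$. Let $\sum_ks^kB_k(p)$ be the Taylor series of $B$ in $s$.

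At almost every $p$ where all $B_k$ vanish, they are all flat. There (\ref{normal}) holds with one projection and $E=B$.

Now consider the $p$ for which $B_k(p)$ is the first nonzero coefficient. At almost all of them $B_0,\ldots,B_{k-1}$ are flat. So $B=s^kB'$ modulo a function flat at these points, where
\[
B':=s^{-k}\Bigl(B-\sum_{j<k}s^jB_j\Bigr)
\]
is smooth. The matrix $B'(p,0)$ is nonzero and trace-free, so it has at least two distinct eigenvalues. Locally, a smooth unitary transformation splits $B'$ into smaller blocks with disjoint spectra. Apply the induction hypothesis to each block, intersect the resulting sets, and multiply by $s^k$. Countably many neighbourhoods suffice, and a measurable set is a countable union of compact sets up to measure zero.~$\square$

\

At a regular point $z$ with branch $h$ put $V(z):=H_h(z)$. Differentiating $(A_1-h)P^1$ shows that $P^1(dA_1)P^1=(dh)P^1$ at $z$. Thus, for every unit vector $v\in\ker(A_1(z)-I)$,
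\begin{equation}
\label{V}
V(z)=\bigl(v^*(A_1)_\xi v,\,-v^*(A_1)_xv\bigr).
\end{equation}
So $V$ is a bounded Borel vector field defined almost everywhere on $\Sigma$. We increase $C_0$ so that $|V|\le C_0$. By Euler's identity, a Lipschitz curve with $\dot\gamma=V(\gamma)$ almost everywhere satisfies
\begin{equation}
\label{euler}
\xi_\alpha\dot x^\alpha=1 .
\end{equation}

\section{Transport equations}
\label{transport}

Let $\psi$ have frequencies in $(-\sigma,\sigma)$, $\sigma\le T_0/2$, and normalise it by $\cL(\Sigma)\int|\psi|^2d\mu=1$. Put
\begin{equation}
\label{X}
X_t:=\hbar^{(n-1)/2}e^{-it(A-\lambda)}\psi(A-\lambda).
\end{equation}
By (\ref{window}), $\|X_t\|_2$ and $\|\partial_tX_t\|_2$ are bounded uniformly in $t$ and $\lambda\ge1$. Therefore any sequence $\lambda\to+\infty$ has a subsequence along which, for all $t$, the kernels of $X_t$ have semiclassical measures \cite{GMMP,Zw}. We work along such a subsequence. So there are positive matrix-valued measures $\mathsf M_t$ with
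\[
\langle\Op(q)X_t\Op(f),X_t\rangle\to\int f(w)\tr\bigl(q(z)\,d\mathsf M_t(z,w)\bigr)
\]
for matrix-valued $q$ and scalar $f$.

We have $\|(\hbar A-I)X_t\|_2=O(\hbar)$, and $A$ commutes with $X_t$. By ellipticity $\mathsf M_t$ is supported in $\Sigma\times\Sigma$, no mass is lost, and $(A_1(z)-I)\mathsf M_t=0$. Put $\nu_t:=\tr\mathsf M_t$. Since $X_tX_t^*=X_t^*X_t=\hbar^{n-1}|\psi|^2(A-\lambda)$, Theorem~\ref{ivrii}(ii) shows that
\begin{equation}
\label{marginals}
\text{both marginals of }\nu_t\text{ equal }\cL/\cL(\Sigma).
\end{equation}

Scalar symbols cannot distinguish two branches at a crossing, and there may be no smooth symbol commuting with $A_1$ that does. We therefore use singular symbols, regularised at a scale $r$.

\begin{definition}
\label{adm}
A family $q_r$, $0<r<r_0$, of smooth matrix-functions supported in a fixed compact set $K\subset T'M$ is \emph{admissible} if there is a closed set $Z\subset T'M$ with $\cL(Z\cap\Sigma)=0$ such that the following hold.

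{\rm(a)} The $q_r$ are uniformly bounded, each $C^k$ norm of $q_r$ is bounded by a power of $1/r$, and each $C^k$ norm of $[A_1,q_r]$ is $O(r^\infty)$.

{\rm(b)} On every compact set disjoint from $Z$, for small $r$, the function $q_r$ equals a fixed function $q$ which commutes with $A_1$. Near each $z\in\Sigma\setminus Z$ we have $qP=\beta P$, where $\beta$ is a smooth scalar and $P$ is the spectral projection of the eigenvalues which equal $1$ at $z$.

{\rm(c)} On $\Sigma$ we have $|\nabla q_r|\le g$ for a fixed $g\in L^1(\cL)$.
\end{definition}

An admissible family defines a bounded function $\beta$ almost everywhere on $\Sigma$. It also defines the derivative $V\beta$ at regular points outside $Z$. Scalar symbols are admissible, admissible families form an algebra, and $V$ obeys the Leibniz rule on it.

\begin{lemma}
\label{transportlemma}
For every admissible family we have $V\beta\in L^1(\cL)$, and for every $f\in C_0^\infty(T'M)$ and all $t'<t$
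\begin{equation}
\label{continuity}
\int\beta(z)f(w)\,d(\nu_t-\nu_{t'})=\int_{t'}^t\!\int(V\beta)(z)f(w)\,d\nu_\tau\,d\tau .
\end{equation}
\end{lemma}

\emph{Proof\ }
Put $r:=\hbar^\varepsilon$. Only finitely many norms of $q_r$ enter the remainders below, so by (a) we can fix $\varepsilon>0$ so small that all these remainders tend to zero. Also by (a), $\hbar^{-1}\Op([A_1,q_r])\to0$. Hence $i[A,\Op(q_r)]=\Op(c_r)+o(1)$ in operator norm, where
\[
c_r:=\tfrac12\bigl(\{q_r,A_1\}-\{A_1,q_r\}\bigr)+i[A_\sub,q_r].
\]
It follows that
\begin{equation}
\label{heisenberg}
\frac d{dt}\langle\Op(q_r)X_t\Op(f),X_t\rangle=\langle\Op(c_r)X_t\Op(f),X_t\rangle+o(1),
\end{equation}
uniformly in $t$.

Let $c$ be the same expression with $q$ in place of $q_r$. We claim that at a regular point $z\notin Z$
\begin{equation}
\label{compress}
PcP=(V\beta)P .
\end{equation}
Write $q=\beta I+q'$ near $z$. By (\ref{V}), the scalar part contributes $(V\beta)P$. The other part satisfies $q'P=Pq'=0$, so $P[A_\sub,q']P=0$. Put $L:=A_1-I$, and let $\partial,\partial'$ be any two partial derivatives. Differentiating $PL=LP$ gives $P(\partial A_1)(I-P)=-P(\partial P)L$ at $z$. Using this, its adjoint, and the derivatives of $q'P=Pq'=0$, we get at $z$
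\begin{align*}
P(\partial A_1)(\partial'q')P&=P(\partial P)Lq'(\partial'P)P,\\
P(\partial q')(\partial'A_1)P&=P(\partial P)q'L(\partial'P)P.
\end{align*}
These are equal because $[L,q']=0$. Hence $P\{A_1,q'\}P=P\{q',A_1\}P$, which proves (\ref{compress}). In particular $|V\beta|\le C(1+g)$.

Now take $\kappa\in C_0^\infty(T'M)$ with $0\le\kappa\le1$ and $\kappa=1$ near $Z\cap K$. The symbols $(1-\kappa^2)q_r$ and $(1-\kappa^2)c_r$ do not depend on small $r$. By (\ref{marginals}) and (\ref{compress}), their contributions to the two inner products in (\ref{heisenberg}) converge to $\int(1-\kappa^2)\beta f\,d\nu_t$ and $\int(1-\kappa^2)(V\beta)f\,d\nu_t$.

To estimate the remaining parts, put $g_r:=(1+|\nabla q_r|^2)^{1/2}$ and $Q:=\Op(\kappa g_r^{1/2})$. Let $p_r$ be $q_r$ or $c_r$. Then $p_r/g_r$ is uniformly bounded and $\Op(\kappa^2p_r)=Q^*\Op(p_r/g_r)Q+o(1)$. The uniform version of Theorem~\ref{ivrii}(ii) gives
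\begin{align*}
|\langle\Op(\kappa^2p_r)X_t\Op(f),X_t\rangle|&\le C\|QX_t\|_2^2+o(1)\\
&\le C\int\kappa^2(1+g)\,d\cL+o(1).
\end{align*}
Integrate (\ref{heisenberg}) in $t$ and let $\hbar\to0$. Then let the support of $\kappa$ shrink to $Z\cap K$. The last integral tends to zero, and we obtain (\ref{continuity}).~$\square$

\section{Almost every trajectory is unbroken}

\begin{theorem}
\label{paths}
Let $J$ be a bounded open interval. There is a probability measure $\mathbb P$ on pairs $(\gamma,w)$, where $w\in\Sigma$ and $\gamma:J\to\Sigma$, such that $(\gamma(t),w)$ has law $\nu_t$ for every $t\in J$. Almost surely, $\gamma$ is an unbroken trajectory and $\dot\gamma=V(\gamma)$ almost everywhere.
\end{theorem}

\subsection{Part 1 of the proof: symbols which separate the branches}

Fix one of the sets $Z$ of Lemma~\ref{strata} and work in a small neighbourhood of it. We use the same notation for subsets of $S^*M$ and for the cones over them. Put $\delta(p):=\dist((p,0),Z)$ and
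\[
\Omega_j:=\{(p,s):\ \delta(p)>0,\ |s|\le j\,\delta(p)\}.
\]
Integration in $s$ shows that
\begin{equation}
\label{integrable}
\delta^{-1}\mathbf 1_{\Omega_3}\ \text{is integrable near }Z .
\end{equation}

Let $\varrho$ be a regularised distance to $Z$ \cite[Chapter VI, \S2]{St}. It is smooth off $Z$, and
\[
C^{-1}\dist(\cdot,Z)\le\varrho\le\tfrac14\dist(\cdot,Z),\qquad|\partial^\alpha\varrho|\le C_\alpha\varrho^{1-|\alpha|}.
\]
Let $\vartheta$ be smooth, zero on $[-1,1]$ and one outside $(-2,2)$. Put $\chi:=\vartheta(s/\varrho)$ and $\zeta_r:=\vartheta(\varrho/r)$. Then $\chi=1$ outside $\Omega_1\cup Z$, and $\varrho$ is comparable with $\delta$ on $\Omega_1$.

In the region $|s|>\varrho/2$, formula (\ref{normal}) gives $|h^a-h^b|\ge C^{-1}\varrho^k$ for some $k$, while all derivatives of $E$ are $O(\varrho^\infty)$. So in this region $A_1$ has a smooth spectral projection $\tilde P^a$ for the eigenvalues close to $h^a$. Write $\tilde P^a$ and $P^a$ as contour integrals of resolvents over a circle of radius comparable with $\varrho^k$. The resolvent identity then shows that
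\begin{equation}
\label{close}
\tilde P^a-P^a=O(\varrho^\infty)\quad\text{with all derivatives.}
\end{equation}

Take $\phi\in C_0^\infty(T'M)$ supported over our neighbourhood and equal to $1$ near $\Sigma\cap Z$. Define
\[
q^a_r:=\phi\,\bigl(\zeta_r\chi\tilde P^a+(1-\zeta_r)P^a\bigr).
\]
This family is admissible. Condition (a) holds because $[A_1,q_r^a]=\phi(1-\zeta_r)[E,P^a]$ is supported where $\varrho\le2r$. Condition (b) holds with $q=\phi\chi\tilde P^a$. For (c), the only terms of $\nabla q^a_r$ that are not obviously bounded are
\[
\phi\zeta_r(\nabla\chi)\tilde P^a\qquad\text{and}\qquad\phi(\nabla\zeta_r)\bigl(\chi(\tilde P^a-P^a)-(1-\chi)P^a\bigr).
\]
We have $|\nabla\chi|+|\nabla\zeta_r|\le C/\varrho$, so (\ref{close}) gives $|\nabla q_r^a|\le C(1+\delta^{-1}\mathbf 1_{\Omega_1})$. This is integrable by (\ref{integrable}).

Let $\beta^a$ be the corresponding function on $\Sigma$. At a point $z$ near $Z$ and outside $\Omega_1\cup Z$, it equals $1$ if $\ker(A_1(z)-I)$ lies in the range of $\tilde P^a$, and $0$ otherwise. Exactly one of the $\beta^a(z)$ equals $1$.

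\subsection{Part 2 of the proof: construction of $\mathbb P$}

We use the superposition principle of Ambrosio and Trevisan \cite[Theorem 7.1]{AT}, which says the following. Let $\mu_t$, $t\in J$, be a weakly continuous family of probability measures on $\R^\infty$. Let $\mathbf c$ be a Borel vector field, each of whose components is integrable with respect to $\mu_t\,dt$. Suppose that $\frac d{dt}\int F\,d\mu_t=\int\mathbf c\cdot\nabla F\,d\mu_t$, in the sense of distributions, for smooth $F$ depending on finitely many coordinates. Then the $\mu_t$ are the marginals of a probability measure on curves which have absolutely continuous coordinates and are integral curves of $\mathbf c$.

Choose finitely many real scalar symbols that embed a neighbourhood of $\Sigma$ in Euclidean space, and use them as coordinates for $z$ and $w$. Let $\beta_1,\beta_2,\ldots$ be the functions $\beta^a$ of Part 1, for all the sets $Z$. Let $\mu_t$ be the image of $\nu_t$ under the injective map
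\[
(z,w)\mapsto(z,w,\beta_1(z),\beta_2(z),\ldots),
\]
and put $\mathbf c:=(V,0,V\beta_1,V\beta_2,\ldots)$ on the image. Admissible families form an algebra, so Lemma~\ref{transportlemma} gives the continuity equation for polynomial $F$. The coordinates are bounded, so $C^1$ approximation gives it for all $F$.

We obtain a measure $\mathbb P$ with marginals $\nu_t$. By Fubini's theorem, almost surely:
\begin{itemize}
\item[(P1)] $\gamma$ is Lipschitz, and for almost every $t$ the point $\gamma(t)$ is regular, lies outside all the $Z$, and $\dot\gamma(t)=V(\gamma(t))$;
\item[(P2)] each $\beta_i(\gamma(t))$ coincides for almost every $t$ with a continuous function of $t$.
\end{itemize}
We need two further almost sure properties:
\begin{itemize}
\item[(P3)] $\gamma$ does not meet $\mathcal N$;
\item[(P4)] if $\gamma(t_0)\in Z$, then $\gamma(t)\notin\Omega_1$ for $t$ near $t_0$.
\end{itemize}

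A path which meets a small ball of radius $r$ in $S^*M$ spends time at least $r/C$ in the doubled ball. By (\ref{marginals}) the expected time spent there is $O(r^{2n-1})$. So the probability of meeting the ball is $O(r^{2n-2})$, and covering $\mathcal N$ by balls proves (P3).

By (\ref{marginals}) and (\ref{integrable}), the function $\delta^{-1}\mathbf 1_{\Omega_3}$ is almost surely integrable along $\gamma$. A path which visits $\Omega_1$ at a point with small $\delta=\delta_0$ stays in $\Omega_3\cap\{\delta\le2\delta_0\}$ for a time $\delta_0/C$. The integral over this time interval is at least $1/(2C)$. By absolute continuity of the integral, this cannot happen with arbitrarily small $\delta_0$. This proves (P4).

\subsection{Part 3 of the proof: the curves are unbroken}

Let $\gamma$ satisfy (P1)--(P4), fix $t_0$ and put $z_0:=\gamma(t_0)$. Let $v(t)$ be a unit vector in $\ker(A_1(\gamma(t))-I)$. We claim that $z_0$ is split and has a branch $h^a$, with projection $P^a$, such that
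\begin{equation}
\label{polar}
\bigl(I-P^a(\gamma(t))\bigr)v(t)=O(|t-t_0|^\infty)\quad\text{for almost every }t\text{ near }t_0 .
\end{equation}

If $z_0$ is regular, take its only branch. Then (\ref{polar}) holds because $[A_1,P^1]$ is flat at $z_0$ and the compression of $A_1-I$ to $\ker P^1$ is invertible near $z_0$.

Otherwise $z_0$ lies in some $Z$, by (P3), and is split by (\ref{normal}). By (P1) and (P4), the functions $\beta^a(\gamma(t))$ take only the values $0$ and $1$ for almost every $t$ near $t_0$. By (P2) they are almost everywhere constant there. So there is one index $a$ with $\tilde P^av(t)=v(t)$ for almost every $t$ on both sides of $t_0$. Now (\ref{close}) gives (\ref{polar}), and letting $t\to t_0$ gives $h^a(z_0)=1$.

Differentiating the flat function $(A_1-h^a)P^a$ shows that $P^a(dA_1-dh^a)P^a$ is flat at $z_0$. Together with (\ref{V}) and (\ref{polar}), this gives (\ref{unbroken}) for almost every $t$ near $t_0$. In particular $\dot\gamma$ has an essential limit at every $t_0$. Hence $\gamma$ is $C^1$ and (\ref{unbroken}) holds for all $t$ near $t_0$.~$\square$

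\section{Unmollified spectral asymptotics}

In this section we prove Theorem~\ref{T2}. We keep the notation of Section~\ref{transport} and take $\sigma$ small, depending only on $A$ and the auxiliary metrics.

\subsection{Part 1 of the proof: every path passes through its source}

\begin{lemma}
\label{source}
If $J\supset[-2\sigma,2\sigma]$, then almost surely $\gamma(t_1)=w$ for some $t_1\in[-2\sigma,2\sigma]$.
\end{lemma}

\emph{Proof\ }
For $z=(x,\xi)$ close to $w=(y,\eta)$ put $\ell(z,w):=\eta(\exp_y^{-1}x)$. By (\ref{euler}), along our paths $\frac d{dt}\ell(\gamma(t),w)=1+O(d(\gamma(t),w))$.

Given $\sigma'>0$, use a partition of unity in frequency to write $\psi$ as a finite sum of functions $e^{-i\tau_j\mu}\psi_j(\mu)$. Here $|\tau_j|<\sigma$ and $\psi_j$ has frequencies in $(-\sigma',\sigma')$. Then $X_t=\sum_jX^j_{t+\tau_j}$, where $X^j$ is built from $\psi_j$. Pass to a further subsequence so that the $X^j$ have measures $\nu^j_\tau$. By the triangle inequality, $\operatorname{supp}\nu_t\subset\bigcup_j\operatorname{supp}\nu^j_{t+\tau_j}$.

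By Theorem~\ref{ivrii}(iii), $d\le C_0\sigma'$ on $\operatorname{supp}\nu_0^j$. Theorem~\ref{paths}, applied to $\psi_j$, then shows that for $|\tau|\le3\sigma$
\[
d\le C_0(|\tau|+\sigma'),\qquad|\ell-\tau|\le C\sigma'+C\tau^2\qquad\text{on }\operatorname{supp}\nu^j_\tau .
\]
Let $\sigma'\to0$, and take $\sigma$ so small that $3C\sigma\le1/2$. We find that for $|t|\le2\sigma$ every point of $\operatorname{supp}\nu_t$ satisfies $d\le C_0|\tau|$ and $|\ell-\tau|\le|\tau|/2$ for some $\tau\in[t-\sigma,t+\sigma]$.

Thus $d\le2C_0|\ell|$ on these supports, $\ell<0$ for $t=-2\sigma$, and $\ell>0$ for $t=2\sigma$. Almost surely the same holds for $(\gamma(t),w)$, first at countably many times and then, by continuity, on the whole interval. At a zero of $\ell(\gamma(t),w)$ we have $\gamma(t)=w$.~$\square$

\subsection{Part 2 of the proof: contribution of nonzero times}

\begin{lemma}
\label{long}
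Let $\Psi$ have frequencies in $\R\setminus\{0\}$. Then $\lambda^{1-n}\sum_k\Psi(\lambda_k-\lambda)\|v_k(x)\|^2$ has integral tending to zero under the hypothesis of Theorem~\ref{T2}{\rm(i)}, and tends to zero in $L^2(M)$ under the hypothesis of Theorem~\ref{T2}{\rm(ii)}.
\end{lemma}

\emph{Proof\ }
By complex conjugation and a partition of unity in frequency, we may assume $\Psi(\mu)=e^{-it_0\mu}\psi(\mu)$, with $\psi$ as above and $t_0\ge3\sigma$. Put
\[
F(t,y):=\hbar^{n-1}\sum_ke^{-it(\lambda_k-\lambda)}\psi(\lambda_k-\lambda)\|v_k(y)\|^2,\qquad F(t):=\int_MF(t,y)\,dy .
\]
Suppose that $|F(t_0)|$, respectively $\|F(t_0,\cdot)\|_{L^2}$, stays away from zero along a sequence $\lambda\to+\infty$. By (\ref{window}), $F$ is uniformly Lipschitz in $t$, so the same is true uniformly on an interval $J_0=[t_0,t_0']$, $t_0'>t_0$. Construct $\nu_t$ and $\mathbb P$ along a subsequence, with $J\supset[-2\sigma,t_0']$.

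Let $\psi_0$ be real, with frequencies in $(-1,1)$ and $\psi_0(0)=1$. For small fixed $r>0$ put $Y:=\hbar^{(n-1)/2}\psi_0(r(A-\lambda))$. By (\ref{window}) and Theorem~\ref{ivrii}(i), uniformly in $y$,
\begin{gather*}
F(t,y)=\int\tr\bigl(Y(x,y)^*X_t(x,y)\bigr)dx+O(r),\\
\int|Y(x,y)|^2dx\le\frac Cr+o(1),\qquad\int|X_t(x,y)|^2dx\le C .
\end{gather*}
By Theorem~\ref{ivrii}(iii), the kernel of $Y$ is microlocalised in $\{d(z,w)\le C_0r\}$. So, with an error $o(1)$ in $L^2(M\times M)$, we may apply to this kernel a microlocal cut-off supported in $\{d(z,w)\le2C_0r\}$. We may likewise multiply it by a cut-off supported in $\{d(x,y)\le2C_0r\}$. Move the cut-off onto $X_t$. The Cauchy--Schwarz inequality, in $(x,y)$ in the first case and in $x$ in the second, gives
\begin{align}
\limsup|F(t)|^2&\le Cr^2+Cr^{-1}\nu_t\{d(z,w)\le2C_0r\},\label{flux1}\\
\limsup\|F(t,\cdot)\|_{L^2}^2&\le Cr^2+Cr^{-1}\nu_t\{d(x,y)\le2C_0r\}.\label{flux2}
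\end{align}

Integrate the right-hand sides over $J_0$. The integral of $r^{-1}\nu_t\{\cdots\}$ is the expectation of $r^{-1}$ times the time which the path spends in the indicated set. This random variable is bounded uniformly in $r$. Indeed, by (\ref{euler}), on any time interval of a fixed small length some linear function of the local coordinates $x(t)$ increases at rate at least $1/2$. Moreover, for small $r$ the variable is zero, unless $\gamma(t_2)=w$, respectively $x(t_2)=y$, for some $t_2\in J_0$.

These exceptional events have probability zero. To see this, recall that almost surely $\gamma$ is unbroken, $w$ is regular, and $\gamma(t_1)=w$ for some $t_1<t_2$. If $\gamma(t_2)=w$, then the periodic extension of $\gamma|_{[t_1,t_2]}$ is unbroken, because $w$ has only one branch. If $x(t_2)=y$, then $w$ is the starting point of an unbroken loop. In either case $w$ lies in a null set by hypothesis, and (\ref{marginals}) applies.

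By dominated convergence, the integral over $J_0$ of the right-hand side of (\ref{flux1}), respectively (\ref{flux2}), tends to zero with $r$. This is a contradiction.~$\square$

\subsection{Part 3 of the proof: the Tauberian argument}

Theorem~\ref{ivrii}(i) and Lemma~\ref{long} show that, for $\Psi$ with frequencies in any bounded interval,
\begin{equation}
\label{equi}
\lambda^{1-n}\sum_k\Psi(\lambda-\lambda_k)\|v_k(x)\|^2\to n\,a(x)\int\Psi\,d\mu .
\end{equation}
This holds after integration over $M$ in case (i), and in $L^2(M)$ in case (ii). By (\ref{window}) and density, it holds for all Schwartz functions $\Psi$.

Take a real $\rho$ as in Theorem~\ref{T1} and put $\Theta(\mu):=\mathbf 1_{\mu>0}-\int_{-\infty}^\mu\rho$. This function decays rapidly, has a single jump, and satisfies $\int\Theta\,d\mu=\int\mu\rho\,d\mu=0$. Also
\[
e(\lambda,x,x)-\int e(\lambda-\mu,x,x)\rho(\mu)\,d\mu=\sum_k\Theta(\lambda-\lambda_k)\|v_k(x)\|^2+O(\lambda^{-\infty}).
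\]
Choose Schwartz functions $\Psi_-\le\Theta\le\Psi_+$ with $\int(\Psi_+-\Psi_-)\,d\mu$ arbitrarily small. By (\ref{equi}), the right-hand side is $o(\lambda^{n-1})$ after integration, respectively in $L^2$. By (\ref{window}) it is uniformly $O(\lambda^{n-1})$, so convergence in $L^2$ implies convergence in every $L^p$, $p<\infty$. Theorem~\ref{T1} completes the proof.~$\square$

\section{Analytic principal symbols}

Let $M$ and $A_1$ be real-analytic. A formal power series which is algebraic over the convergent series is itself convergent; this is a case of Artin's theorem \cite{Ar}. Hence the branches at a split point may be taken to be analytic eigenvalues of $A_1$. Merge those with equal Taylor series, and let $P$ be the spectral projection of the eigenvalues near $1$. The formal identity
\[
P^a\prod_{b\ne a}(h^a-h^b)=P\prod_{b\ne a}(A_1-h^b)
\]
shows that the $P^a$ may be taken to be analytic too. So near a split point, $\Sigma$ is a union of analytic sheets $\{h^a=1\}$. All its points are split, and the regular ones are those lying on just one sheet.

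\begin{lemma}
\label{analytic}
An unbroken trajectory through a regular point is analytic and is determined by that point. Locally it is a Hamiltonian trajectory of one analytic branch, and it is regular except at isolated times.
\end{lemma}

\emph{Proof\ }
This is clear near the initial time. Let $t_0$ be an interior time of the trajectory $\gamma$ which is an endpoint of the maximal open interval where the assertions hold. On the good side of $t_0$, by analyticity, $\gamma$ coincides with a trajectory $\gamma_a$ of a branch $h^a$ at $\gamma(t_0)$. The curve $\gamma_a$ is analytic across $t_0$, and for $b\ne a$ the function $h^b(\gamma_a)-1$ has at most a zero of finite order at $t_0$.

By (\ref{unbroken}), $\gamma$ has a two-sided Taylor expansion at $t_0$, which must be that of $\gamma_a$. Hence $h^b(\gamma(t))\ne1$ for $b\ne a$ and $t\ne t_0$ close to $t_0$. So $\gamma=\gamma_a$ on both sides of $t_0$, contradicting maximality.~$\square$

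\begin{remark}
\label{finite}
{\rm Suppose instead that $A_1$ has smooth local eigenvalues $h^a$, and that wherever two non-identical ones meet, $H_{h^a}^kh^b\ne0$ for some $k\ge1$. This is the setting of \cite{KR}. The last paragraph of the proof shows that every unbroken trajectory is then a Hamiltonian trajectory of the $h^a$, without switching.}
\end{remark}

\subsection{Proof of Theorem \ref{T3}}

Sufficiency is Theorem~\ref{T2}(i). Suppose that (\ref{twoterm}) holds for all lower order terms but the nonperiodicity condition fails.

\

\textbf{Step 1.}
We show that, for every classical operator $B$ of order zero and every Schwartz function $\Psi$,
\begin{equation}
\label{Bzero}
\Tr\bigl(B\Psi'(A-\lambda)\bigr)=o(\lambda^{n-1}).
\end{equation}
We may assume $B$ symmetric. Put $f_\lambda(s):=\lambda^{1-n}\Tr\Psi(A+sB-\lambda)$. Formula (\ref{twoterm}) for $A+sB$ gives $f_\lambda(s)\to na\int\Psi\,d\mu$, which does not depend on $s$. Since $f_\lambda'(s)=\lambda^{1-n}\Tr(B\Psi'(A+sB-\lambda))$, it suffices to prove that $|f'_\lambda(s)-f'_\lambda(0)|\le C|s|$ for $|s|\le1$, uniformly in $\lambda$.

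Write $\Psi'(\mu)=\Psi_1(\mu)(\mu+i)^{-n-1}$ and $R_s:=(A+sB-\lambda+i)^{-1}$. By (\ref{window}) and the resolvent identity, $\Tr|R_s|^{n+1}\le C\lambda^{n-1}$. H\"older's inequality then bounds the trace norm of $R_s^{n+1}-R_0^{n+1}$ by $C|s|\lambda^{n-1}$. Duhamel's formula gives $\|\Psi_1(A+sB-\lambda)-\Psi_1(A-\lambda)\|\le C|s|$. The required bound follows.

\

\textbf{Step 2.}
Let $w$ be a regular point on an unbroken trajectory of period $T$. By Lemma~\ref{analytic}, the branch $h$ and its projection $P$ continue analytically along the trajectory. So there is an analytic Poincar\'e map near $w$, whose fixed points describe all such pairs $(w',T')$ close to $(w,T)$.

Countably many of these neighbourhoods cover all the pairs. For one of them the fixed points must have positive measure, and then the Poincar\'e map is the identity. By (\ref{euler}) the period equals $\oint\xi_\alpha dx^\alpha$, which is constant in a connected family of closed trajectories of equal energy. Thus the flow $\Phi^t$ of the continued branch satisfies $\Phi^T=\mathrm{id}$ in a conic neighbourhood of some regular point $w_0$.

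\

\textbf{Step 3.}
Let $B$ be microlocally supported in a small cone around $w_0$, with principal symbol $q=Pq$. We use the standard leading order construction of the propagator, as in \cite[Sections 2 and 3]{CDV} and \cite{De}, which needs only the smoothness of $h$ and $P$.

It gives Fourier integral operators $K_t$, $0\le t\le T$, of order zero, associated with $\Phi^t$, with $K_0=B$. Their principal symbols take values in the range of $P$ and solve a linear transport equation along the flow. This equation expresses the fact that $(-i\partial_t+A)K_t$, which has order zero, has a principal symbol $e_t$ with $Pe_t=0$.

Let $\kappa$ be a homogeneous cut-off equal to $1$ near the set where $h$ meets another eigenvalue. This set is closed and of measure zero. Off it, $A_1-h$ is invertible on $\ker P$. So adding to $K_t$ an operator of order $-1$ replaces $e_t$ by $\kappa e_t$. Duhamel's formula, Egorov's theorem and Theorem~\ref{ivrii}(ii) now give, with $X_0$ from (\ref{X}),
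\[
\limsup\|(e^{-iTA}B-K_T)X_0\|_2\le C\int_0^T\Bigl(\int(\kappa\circ\Phi^t)^2d\cL\Bigr)^{1/2}dt ,
\]
where the inner integral is over the cone. Terms of order $-1$ do not affect the left-hand side. Shrinking the support of $\kappa$, we conclude that the left-hand side is zero.

Since $\Phi^T=\mathrm{id}$, the operator $K_T$ is pseudodifferential. Its principal symbol is $uq$, where $u$ is an invertible map of the range of $P$. Choose $q:=u^{-1}fP$, with scalar $f\ge0$ and $f(w_0)>0$. Then, by (\ref{marginals}),
\[
\lambda^{1-n}\Tr\bigl(Be^{-iTA}|\psi|^2(A-\lambda)\bigr)=\langle K_TX_0,X_0\rangle+o(1)\to\frac1{\cL(\Sigma)}\int_{h=1}f\,d\cL>0 .
\]
If $2\sigma<T$, then $e^{-iT\mu}|\psi(\mu)|^2$ has integral zero, so it is the derivative of a Schwartz function. This contradicts (\ref{Bzero}).~$\square$

\subsection{An example}

\begin{example}
\label{zoll}
{\rm On the $2$-sphere consider the analytic metrics
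\[
g_\pm:=(1\pm\cos^2\theta\sin^2\theta)^2d\theta^2+\sin^2\theta\,d\varphi^2 .
\]
Let $A_1:=\operatorname{diag}(|\xi|_{g_+},|\xi|_{g_-})$, with arbitrary lower order terms. A geodesic of $g_\pm$ with Clairaut constant $p\in(0,1)$ crosses the equator, where the two eigenvalues coincide. Between consecutive crossings its longitude advances by
\[
2\int_{\arcsin p}^{\pi/2}\frac{(1\pm\cos^2\theta\sin^2\theta)\,p\,d\theta}{\sin\theta\sqrt{\sin^2\theta-p^2}}=\pi\pm\frac\pi2\,p(1-p^2),
\]
as the substitution $\cos\theta=\sqrt{1-p^2}\sin\alpha$ shows.

The geodesic is closed only for countably many $p$. By Lemma~\ref{analytic} the nonperiodicity condition holds, and so does (\ref{twoterm}). On the other hand, a trajectory which follows $g_+$ in one hemisphere and $g_-$ in the other advances by exactly $2\pi$. So almost every point of $\Sigma$ lies on a periodic broken trajectory. These broken trajectories are even $C^1$, since the metrics agree to first order on the equator.}
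\end{example}

\section{Proof of Theorem \ref{T4}}

For an operator $\nabla^*\nabla-E$, where $\nabla$ has curvature $\Omega$ and $M$ has scalar curvature $\mathcal R$, the heat coefficients are \cite[Section 4.1]{Gi}
\[
\alpha_1=\int\tr\Bigl(E+\frac{\mathcal R}6\Bigr),\qquad
\alpha_2=\int\tr\Bigl(\frac{E^2}2+\frac{\mathcal RE}6+\frac{\Omega_{jk}\Omega_{jk}}{12}\Bigr)+\ldots,
\]
where the omitted terms depend only on $g$ and $m$.

Write $A=W+U$ with $U$ a Hermitian matrix-function. Let $\sigma_j$ be the components of $\sigma$ in a local orthonormal frame, and put $\omega_j:=\frac12(\sigma_jU+U\sigma_j)$. By the Lichnerowicz formula, $A^2$ has the above form, with connection $\nabla_j+i\omega_j$ and
\[
E=-\frac{\mathcal R}4+\sum_j\omega_j^2-U^2+\frac i2\sum_j[\sigma_j,\nabla_jU].
\]

For $S\subset\{1,\ldots,n\}$ of odd cardinality, let $\sigma_S$ be the product of the $\sigma_j$, $j\in S$, multiplied by a power of $i$ so as to be Hermitian. These $2^{n-1}=m^2$ matrices form an orthogonal basis. Moreover, $\sigma_j$ commutes with $\sigma_S$ if $j\in S$ and anticommutes with it otherwise. Expanding $U=\sum_SU_S\sigma_S$, we obtain
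\[
\alpha_1(A)-\alpha_1(W)=\int\tr\Bigl(\sum_j\omega_j^2-U^2\Bigr)=m\int\sum_S(|S|-1)\,U_S^2 .
\]
This is nonnegative. It vanishes exactly when $U=\sum_j\sigma_j\omega_j$ with real scalars $\omega_j$.

In that case put $F:=d\omega$ and $|F|^2:=\sum_{j<k}F_{jk}^2$. Then $E=-\mathcal R/4+i\sum_{j<k}F_{jk}\sigma_j\sigma_k$, and the trace-free curvature of $\nabla$ acquires the scalar summand $iF_{jk}$. So $\tr E$ is unchanged, $\tr E^2$ increases by $m|F|^2$, and $\tr\Omega_{jk}\Omega_{jk}$ decreases by $2m|F|^2$. Hence
\[
\alpha_2(A)-\alpha_2(W)=\Bigl(\frac12-\frac16\Bigr)m\int|F|^2 .
\]
Finally, $e^{i\theta}We^{-i\theta}=W-\sigma^\alpha\partial_\alpha\theta$, which gives the remaining assertions.~$\square$

\section{Bibliographic review}
\label{review}

For scalar operators, the role of periodic trajectories was discovered by Duistermaat and Guillemin \cite{DG}. The oscillating term which appears when these have positive measure is treated in \cite{SV}.

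Ivrii \cite{Iv82,Iv84,Iv98} proved the remainder estimate $O(\lambda^{n-1})$ for arbitrary systems, and our Theorem~\ref{ivrii} is taken from his work. He also obtained two-term asymptotics with variable multiplicities, under conditions which make the set of trajectories meeting the crossings small (see \cite[Section 10]{AFV}) or which are expressed through generalised Hamiltonian trajectories \cite[Section 2.1.4]{Iv16}. The latter solve a differential inclusion and may change branch at a crossing. The crossing trajectories have full measure in Example~\ref{zoll}, and so do the periodic generalised ones.

Rozenblyum \cite{Ro} treated smoothly diagonalisable symbols with transversal crossings. Kamotski and Ruzhansky \cite{KR} extended this to crossings of finite order, assuming that the periodic broken trajectories have measure zero. Theorem~\ref{T2} needs neither diagonalisability nor finite order. By Remark~\ref{finite}, its hypothesis is weaker in their setting as well.

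The correct second coefficient for simple eigenvalues was found in \cite{CDV}, following work of Safarov. The resolvent symbol used in our proof of Theorem~\ref{T1} appears on page 226 of \cite{Iv84}. Avetisyan, Sj\"ostrand and Vassiliev \cite{ASV} used it to rederive the formula of \cite{CDV}, again for simple eigenvalues. We follow their strategy, and keep the divided differences so that the result survives at crossings.

Several ideas in the proof of Theorem~\ref{T2} have precedents. Matrix-valued semiclassical measures come from \cite{GMMP}. Their propagation through degenerate crossings of codimension one, with smooth eigenvalues and projections, is studied in \cite{DFJ}. Semiclassical measures were combined with the theory of rough flows, for scalar Schr\"odinger operators, in \cite{AF}. Estimates (\ref{flux1}) and (\ref{flux2}) are in the spirit of Galkowski's bounds for eigenfunctions in terms of defect measures \cite{Ga}. The induction in Lemma~\ref{strata} is modelled on Rellich's argument for analytic families of matrices. To our knowledge Theorem~\ref{paths}, which assumes nothing about the crossings, is new.

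Li and Strohmaier \cite{LS} extended the characterisation of the massless Dirac operator in \cite{CDV} to Dirac type operators in all dimensions. They showed that such an operator is a generalised Dirac operator if and only if the second coefficient of the matrix-valued spectral function vanishes at every point. Theorem~\ref{T4} concerns a narrower class of operators but uses the eigenvalues alone. It is a short consequence of the known heat coefficients, see \cite{BG,Gi}.

\end{document}
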